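\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,bm,enumerate}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{que}[dfn]{Question}

\newcommand{\1}{\bm{1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\DeclareMathOperator{\vol}{vol}

\title{A Maynard--Tao theorem for systems of linear forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a common generalization of the Maynard--Tao theorem and the qualitative Green--Tao--Ziegler theorem. Among any $k(t,m)$ jointly admissible systems of $t$ linear forms, each of finite complexity, there are $m$ whose forms are infinitely often all prime. Hence the prime solutions of every admissible system of finite complexity contain bounded clusters.

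We also find such clusters, consisting of consecutive primes, on almost every admissible line in a given direction. This yields bounded gaps between prime $t$-tuples for almost all admissible shifts, between the three-prime representations of every large odd integer, and between Goldbach primes for almost all even integers. The last case settles a problem of Akeno.
\end{abstract}

\maketitle

\section{Introduction}

Write $\PP$ for the primes. By a \emph{form} we mean a non-constant affine-linear map $\psi\colon\Z^d\to\Z$, with linear part $\dot\psi$. A finite collection of forms is \emph{admissible} if their product has no fixed prime divisor and their linear parts are all positive at some point of $\R^d$. It is \emph{prime-producing} if, for every $Y$, there is a point at which all the forms take prime values larger than $Y$. Dickson's conjecture, as extended in \cite{GT10}, predicts that every admissible collection is prime-producing.

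Two general results are known, and they lie at opposite extremes. Call two forms \emph{parallel} if their linear parts are proportional. A system $\Psi=(\psi_1,\dots,\psi_t)$ has \emph{finite complexity} if no two of its forms are parallel. Green, Tao and Ziegler \cite{GT10,GT12,GTZ} proved the conjecture for such systems. When $d=1$ all forms are parallel. Here Maynard \cite{May,May2} and Tao (see \cite{Poly}) proved that any admissible collection of $k(m)$ forms contains $m$ that are together prime-producing.

To find small gaps in the set
$$ \PP(\Psi)=\{n\in\Z^d:\Psi(n)\in\PP^t\}, $$
one has to treat $\Psi(n)$ and $\Psi(n+v)$ together, and this collection lies at neither extreme. A basic example is the set of Goldbach primes $\PP(N)=\PP\cap(N-\PP)$, whose average gap is $\mathfrak S(N)^{-1}(\ln N)^2$ for almost all even $N$, where $\mathfrak S(N)$ is the singular series. The following constants are those of Akeno \cite{Ak}.

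\begin{dfn}
Let $g_\epsilon(N)$ be the least gap between elements of $\PP(N)$ exceeding $N^{1-\epsilon}$. Then $\Xi$ is the infimum of all $\gamma$ such that, for each $\epsilon>0$, almost all even $N$ satisfy $g_\epsilon(N)\le\gamma\,\mathfrak S(N)^{-1}(\ln N)^2$. The constant $\Xi^*\le\infty$ is defined in the same way from the inequality $g_\epsilon(N)\le\gamma$.
\end{dfn}

Improving bounds of Mikawa--Nakamura and of Tsuda, Akeno proved $\Xi\le0.76542\ldots$, and posed the problems of showing $\Xi=0$ and $\Xi^*<\infty$. The same paper shows that the direct analogue of the Maynard--Tao sieve cannot give $\Xi^*<\infty$, even with the best possible level of distribution.

We solve the corresponding problem for all systems of finite complexity.

\begin{thm}\label{main}
For all $t,m\ge1$ there is $k=k(t,m)$ with the following property. Let $\Psi_1,\dots,\Psi_k\colon\Z^d\to\Z^t$ be systems of finite complexity whose union is admissible. Then, for all large $X$,
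$$ \#\{n\in[-X,X]^d:\ \Psi_j(n)\in\PP^t\text{ for at least $m$ indices }j\}\gg\frac{X^d}{(\ln X)^{tk}}. $$
In particular, the union of some $m$ of the systems is prime-producing.
\end{thm}

The case $t=d=1$ is the Maynard--Tao theorem. The case $\Psi_1=\dots=\Psi_k$ is the qualitative Green--Tao--Ziegler theorem, whose machinery we use. Without the hypothesis of finite complexity, the statement would contain the twin prime conjecture.

When the $\Psi_j$ are translates of one system $\Psi$, Theorem \ref{main} gives bounded clusters in $\PP(\Psi)$. Our second theorem places them on almost every admissible line in a given direction, and makes the primes consecutive.

\begin{thm}\label{lines}
For all $t,m\ge1$ there is $H=H(t,m)$ with the following property. Let $d\ge 2$, and let $(\psi_1,\dots,\psi_t)$ be a system of finite complexity in the variables $(x,a)\in\Z\times\Z^{d-1}$, in which every form involves $x$. The linear parts are fixed, while the constant terms may depend on $X$. Let $\cI\times\cB$ be a box with all sides $\asymp X$, on which $\psi_i\asymp X$ for every $i$.

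Consider the integer points $a\in\cB$ for which the polynomial $x\mapsto\prod_i\psi_i(x,a)$ has no fixed prime divisor. For all but $o(X^{d-1})$ of them, there are integers $x_1<\dots<x_m\le x_1+H$ in $\cI$ such that, for every $i$,
$$ \psi_i(x_1,a),\ \dots,\ \psi_i(x_m,a) $$
are consecutive primes, in increasing or decreasing order.
\end{thm}

\begin{cor}\label{examples}
Fix $t,m\ge2$.
\begin{enumerate}[(i)]
\item For all but $o(X^{t-1})$ admissible tuples $(0,a_2,\dots,a_t)$ with $0<a_i\le X$, some subinterval of $[X,2X]$ of length $H(t,m)$ contains $m$ integers $x$ for which $x,x+a_2,\dots,x+a_t$ are all prime.
\item Every large odd $N$ has $m$ representations $N=p_j+q_j+r_j$ in which each of $(p_j)$, $(q_j)$, $(r_j)$ runs through $m$ consecutive primes in an interval of length $2H(3,m)$.
\item For almost all even $N$ there are $m$ consecutive primes $p_j\ge N/5$, in an interval of length $H(2,m)$, such that the numbers $N-p_j$ are also consecutive primes. In particular,
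$$ \Xi^*<\infty\quad\text{and}\quad\Xi=0. $$
\end{enumerate}
\end{cor}

There is also an infinite version of Theorem \ref{main}. For the single forms $n+h_j$ it is due to Tao and Ziegler \cite{TZ}.

\begin{thm}\label{infinite}
Let $\Psi_1,\Psi_2,\ldots\colon\Z^d\to\Z^t$ be systems of finite complexity, every finite union of which is admissible. Then there is an infinite subsequence, every finite union of which is prime-producing.
\end{thm}

\begin{cor}\label{translates}
Let $\Psi$ be an admissible system of finite complexity on $\Z^d$.
\begin{enumerate}[(i)]
\item For each $m$, the tuples $(v_1,\dots,v_m)\in\Z^{dm}$ for which $\bigcup_j\Psi(\cdot+v_j)$ is prime-producing have positive lower density.
\item There are sequences $(a_i)$ and $(b_j)$ in $\Z^d$, along each of which all forms of $\Psi$ tend to infinity, such that $a_i+b_j\in\PP(\Psi)$ whenever $i<j$.
\end{enumerate}
\end{cor}

The closest earlier work is that of Bienvenu, Shao and Ter\"av\"ainen \cite{BST}, which extends the treatment of the ternary Goldbach equation by Matom\"aki and Shao \cite{MS}. For a large tuple $\cH$ and under the natural local conditions, they find $n$ such that each set $\psi_i(n)+\cH$ contains several primes. The positions of these primes in $\cH$ may vary with $i$, so one does not obtain two nearby points of $\PP(\Psi)$. A similar mismatch causes the bounded error in the Goldbach equation in Akeno's bounded gap theorem \cite{Ak}. Pintz \cite{Pin} obtained one and the same pattern of primes at all terms of a long arithmetic progression. That argument rests on Szemer\'edi's theorem and needs translation invariance.

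Our values of $k(t,m)$ and $H(t,m)$ are computable but very large. Our exceptional sets are only shown to have density zero, whereas the results of \cite{Ak} save any power of $\ln X$.

\subsection{Remark on the method}

The obstruction in \cite{Ak} concerns a single weight under which a fixed tuple contains more than one Goldbach prime on average. We do not look for such a weight. Informally, we would like to sieve near $p$ to find many $h$ with $p+h$ prime, and then sieve near $N-p$ using only those $h$.

A sieve cannot be run at one given integer $p$. We show, however, that its conclusion holds at \emph{every} point once the indicator functions of prime patterns are replaced by suitable dense models, and that this is so for all subtuples at once. Ramsey's theorem then supplies a pattern common to all the forms.

Pointwise lower bounds for a dense model go back to \cite{MS,BST}. What we add is a separate model for each pattern in each subtuple, and the matching of these patterns. Our use of Ramsey's theorem follows the classical proof that an intersection of $\Delta^*$-sets is a $\Delta^*$-set.

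\subsection{Organization}

Section \ref{LV} shows that the primes remain Gowers uniform after multiplication by a Maynard--Tao weight. Section \ref{ML} contains a dense model lemma and a counting lemma. In Section \ref{MT} we combine these with the sieve. Section \ref{RM} matches the patterns and completes the proofs.

\subsection{Notation}

The parameter $X$ tends to infinity along an arbitrary sequence. An object is \emph{fixed} if it does not depend on $X$, and implied constants may depend on fixed objects. The relation $\asymp$ is used only between positive quantities.
\begin{itemize}
\item We put $w=\ln\ln\ln X$, $W=\prod_{p\le w}p$ and $B=\frac{\varphi(W)}W\ln X$. Thus $W\ll(\ln\ln X)^2$.
\item $P$ is a prime with $P\asymp X/W$, and $\Z_P=\Z/P\Z$. A function on $\Z$ is regarded as a function on $\Z_P$ by restricting it to $(-P/2,P/2)$.
\item $\E$ denotes an average, $\tau$ is the divisor function, and $e(\alpha)=e^{2\pi i\alpha}$.
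\item For real $f$, the Gowers norm is given by
$$ \|f\|_{U^s}^{2^s}=\E_{x\in\Z_P,\,h\in\Z_P^s}\prod_{\omega\in\{0,1\}^s}f(x+\omega\cdot h). $$
For an interval $\cI$, the norm $\|f\|_{U^s(\cI)}$ is defined by averaging instead over the integer points $(x,h)$ with all $x+\omega\cdot h\in\cI$.
\item A \emph{nilsequence} is a sequence $\beta(n)=\Theta(g^ng_0\Gamma)$, where $G/\Gamma$ is a fixed nilmanifold with $G$ connected and simply connected, and $\Theta$ has supremum and Lipschitz constant $O(1)$. The data $g,g_0,\Theta$ may depend on $X$.
\end{itemize}

\section{Level of distribution}\label{LV}

\begin{dfn}
A \emph{prepared tuple} is a family of forms $\ell_j(x)=a_jWx+r_j$, indexed by a fixed finite set, with the following properties. The integers $a_j$ and $a_jr_l-a_lr_j$ $(j\ne l)$ are fixed and nonzero, $(r_j,W)=1$, and $\ell_j(x)\asymp X$ for $|x|\le P$.
\end{dfn}

For large $X$, each $\ell_j$ has exactly one root modulo every prime $p>w$, and these roots are distinct.

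Fix $s\ge2$ and put $\theta_s=4^{-s}/8$. Let $K$ be a subset of the index set, and let $F$ be a fixed smooth real function on $[0,\infty)^K$ that vanishes when $\sum_ju_j>\theta_s$. We call
$$ \nu_F(x)=B^{|K|}\Bigg(\sum_{d_j\mid\ell_j(x)\ (j\in K)}\ \prod_{j\in K}\mu(d_j)\cdot F\Big(\Big(\frac{\ln d_j}{\ln X}\Big)_{j\in K}\Big)\Bigg)^2\qquad(x\in\Z) $$
a \emph{weight of order $s$}. Put
$$ I(F)=\int_{[0,\infty)^K}\Big(\Big(\prod_{j\in K}\frac{\partial}{\partial u_j}\Big)F\Big)^2du. $$
If $K$ is empty, then $F$ is a constant and $\nu_F=I(F)=F^2$. Let $F^j$ and $F^{jl}$ be the restrictions of $F$ to $u_j=0$ and to $u_j=u_l=0$. By the support condition,
\begin{equation}\label{atprime}
\nu_F(x)=B\,\nu_{F^j}(x)\quad\text{if $j\in K$, $|x|\le P$ and $\ell_j(x)\in\PP$}.
\end{equation}

The next theorem upgrades the two usual mean values of the sieve to estimates in the Gowers norms.

\begin{thm}\label{uniform}
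Let $\nu_F$ be a weight of order $s$ and let $j\in K$. Then
$$ \|\nu_F-I(F)\|_{U^{2s}}=o(1),\qquad \|\1_\PP(\ell_j)\,\nu_F-I(F^j)\|_{U^s}=o(1). $$
\end{thm}

\subsection{Preliminaries}

Our information on primes is the following case of a theorem of Shao and Ter\"av\"ainen \cite[Theorem 1.3]{ST}.

\begin{lem}[Bombieri--Vinogradov theorem for nilsequences]\label{BV}
Let $\beta$ be a nilsequence, let $Y\asymp X$ and fix $A\ge2$. There is a fixed $C\ge A$ such that, with $z=(\ln Y)^C$ and $V=\prod_{p\le z}p$,
$$ \sum_{D\le Y^{1/5}}\max_{(b,D)=1}\Bigg|\sum_{\substack{n\le Y\\ n\equiv b\bmod D}}\Big(\Lambda(n)-\frac{DV}{\varphi(DV)}\1_{(n,V)=1}\Big)\beta(n)\Bigg|\ll\frac Y{(\ln Y)^A}. $$
\end{lem}

The inequality $C\ge A$ is not recorded in \cite{ST}, but it is automatic. Their estimate holds with the same $C$ for $\beta(n)=e(n/q)$, where $q$ is the least prime above $z$. For this choice the term $D=1$ is $\asymp Y/q$, by the Siegel--Walfisz theorem and the fundamental lemma of the sieve.

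We also quote three facts about the Gowers norms.

\begin{lem}\label{quoted}
Fix $s\ge2$ and $C\ge1$. In (a) and (b), let $\nu\colon\Z_P\to[0,\infty)$ satisfy $\|\nu-1\|_{U^{2s}}=o(1)$, and let $f$ be real with $|f|\le C\nu$.
\begin{enumerate}[(a)]
\item If $f\ge0$, there is $\tilde f\colon\Z_P\to[0,C]$ with $\|f-\tilde f\|_{U^s}=o(1)$.
\item If $\sum_{x\in\cI}f(x)\beta(x)=o(P)$ for all intervals $\cI\subseteq(-P/2,P/2)$ and all $(s-1)$-step nilsequences $\beta$, then $\|f\|_{U^s}=o(1)$.
\item Let $\cI$ be any interval of length $\asymp P$, and let $f\colon\cI\cap\Z\to\R$ satisfy $\sum_\cI|f|\ll P$ and $\|f\|_{U^s(\cI)}=o(1)$. Then $\sum_{x\in\cI}f(x)\beta(x)=o(P)$ for every $(s-1)$-step nilsequence $\beta$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is the dense model theorem of Dodos and Kanellopoulos \cite[Corollary 4.4]{DK}. Part (b) is their relative form \cite[Section 5]{DK} of the inverse theorem of \cite{GTZ}. It is stated there for functions on an interval occupying a small fixed proportion of $\Z_P$, so we cut $\Z_P$ into $O(1)$ such intervals and use the triangle inequality. Part (c) is \cite[Corollary 11.6]{GT10}.
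\end{proof}

\subsection{Correlation of the weights}

For $w\le z\le(\ln X)^{O(1)}$, put
$$ \Lambda_z(n)=\prod_{w<p\le z}\frac p{p-1}\1_{p\nmid n}. $$
The computation below follows \cite[Appendix D]{GT10} and \cite[Section 4]{Poly}.

\begin{lem}\label{corr}
Let $r\le4^s$. For $i\le r$, let $\nu_i$ be either a weight $\nu_{F_i}$ of order $s$, or a product $\Lambda_z(\ell)\nu_{F_i}$, where $\ell$ belongs to the prepared tuple of $\nu_{F_i}$ but is not used in $\nu_{F_i}$. The tuples may vary with $i$. Let $L_1,\dots,L_r$ be pairwise non-parallel forms on $\Z^d$, with fixed linear parts and arbitrary constant terms. Let $\cC\subset\R^d$ be a convex body whose points have size $O(P)$.
\begin{enumerate}[(a)]
\item We have
$$ \sum_{y\in\cC\cap\Z^d}\ \prod_{i\le r}\nu_i(L_i(y))=\vol(\cC)\prod_{i\le r}I(F_i)+o(P^d). $$
\item Fix $0<\rho\le1/10$, and let $\ell_j$ be a form used in $\nu_{F_1}$. The points $y$ for which $\ell_j(L_1(y))$ has a prime factor at most $X^\rho$ contribute at most $(C\rho^2+o(1))P^d$, where $C$ does not depend on $\rho$.
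\end{enumerate}
Both statements also hold for the sum over $y\in\Z_P^d$, with $P^d$ in place of $\vol(\cC)$.
\end{lem}

\begin{proof}
Expand the squares. The terms are indexed by tuples $\bm d$ of squarefree integers coprime to $W$, whose least common multiple $q$ is at most $X^{2r\theta_s}\le X^{1/4}$. Each $q$ arises from at most $\tau(q)^{O(1)}$ tuples. The term belonging to $\bm d$ is a coefficient of size at most $(\ln X)^{O(1)}$ times
$$ S_{\bm d}=\sum_{y\in\cC\cap\Z^d}\ \prod_{p>w}h_{p,\bm d}(y). $$
Here $h_{p,\bm d}$ is a function of $y\bmod p$, made up of the divisibility conditions at $p$ and the factors at $p$ of the functions $\Lambda_z$.

A residue class to a modulus $n\le P$ contains $\vol(\cC)n^{-d}+O((P/n)^{d-1})$ points of $\cC$. Split $S_{\bm d}$ into classes modulo $q$. In each class, sift by the primes $w<p\le z$ with $p\nmid q$, using the fundamental lemma \cite[Lemma 6.3]{IK} in dimension $r$ and with level $X^{1/8}$. We get
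$$ S_{\bm d}=\big(1+O(e^{-\sqrt{\ln X}})\big)\vol(\cC)\prod_{p>w}\E\, h_{p,\bm d}+O\big(qX^{1/4+o(1)}P^{d-1}\big). $$
The product is at most $(\ln X)^{O(1)}/q$. Hence both errors contribute $o(P^d)$ after summation over $\bm d$.

For the main term, extend each $F_i$ to a smooth compactly supported function on the whole space, and write
$$ F_i(u)=\int\widehat F_i(\xi)\exp\Big(-\sum_j(1+\mathrm i\xi_j)u_j\Big)d\xi $$
with $\widehat F_i$ of rapid decay. Let $j$ now run over the disjoint union of the $r$ index sets, and let $n$ be its size. Put $\sigma_j=(1+\mathrm i\xi_j)/\ln X$, and define $\sigma_j'$ from the variable $\xi_j'$ of the second factor in the square. The main term becomes
$$ \vol(\cC)\iint\prod_i\widehat F_i(\xi)\widehat F_i(\xi')\cdot B^n\prod_{p>w}E_p\ d\xi\,d\xi',\qquad E_p=\E_{y\bmod p}\prod_{i\le r}g_{i,p}(L_i(y)). $$
Here $g_{i,p}(x)$ is the product of the factors
$$ (1-p^{-\sigma_j}\1_{p\mid\ell_j(x)})(1-p^{-\sigma_j'}\1_{p\mid\ell_j(x)}) $$
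over the indices $j$ of $\nu_{F_i}$, and of the factor at $p$ of $\Lambda_z(\ell(x))$ if this is present. The rearrangement is justified because the underlying series converges absolutely, with sum at most $(\ln X)^{O(1)}$.

We have $g_{i,p}=O(1)$ and $\E|g_{i,p}-1|\ll1/p$. The values $L_i(y)\bmod p$ are uniform and pairwise independent. The roots of a prepared tuple are distinct, and the factor from $\Lambda_z$ has mean $1$. Therefore
$$ E_p=1-\frac1p\sum_j\big(p^{-\sigma_j}+p^{-\sigma_j'}-p^{-\sigma_j-\sigma_j'}\big)+O(p^{-2}). $$
With $\zeta_W(\sigma)=\prod_{p>w}(1-p^{-\sigma})^{-1}$, it follows that
$$ \prod_{p>w}E_p=(1+o(1))\prod_j\frac{\zeta_W(1+\sigma_j+\sigma_j')}{\zeta_W(1+\sigma_j)\zeta_W(1+\sigma_j')}. $$
For $|\sigma|\ll(\ln X)^{-1/2}$ with $\Re\sigma>0$, we have $\zeta_W(1+\sigma)=(1+o(1))\varphi(W)/(W\sigma)$. Thus, for $|\xi|,|\xi'|\le\sqrt{\ln X}$,
$$ B^n\prod_{p>w}E_p=(1+o(1))\prod_j\frac{(1+\mathrm i\xi_j)(1+\mathrm i\xi_j')}{2+\mathrm i\xi_j+\mathrm i\xi_j'}. $$
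Outside this range the left side is at most $(\ln X)^{O(1)}$ in size, so it is $\ll(1+|\xi|+|\xi'|)^{O(1)}$ everywhere. Dominated convergence and the identity
$$ \frac1{2+\mathrm i\xi_j+\mathrm i\xi_j'}=\int_0^\infty e^{-(1+\mathrm i\xi_j)u}e^{-(1+\mathrm i\xi_j')u}\,du $$
now give (a).

For (b), insert the condition $p_0\mid\ell_j(L_1(y))$ and sum over the primes $w<p_0\le X^\rho$. The modulus $q$ becomes $[q,p_0]$, and the errors still total $o(P^d)$ because $\frac34+2\rho<1$. In the main term, the factor $E_{p_0}\asymp 1$ (in absolute value) is replaced by a quantity of size
$$ \ll\frac{|1-p_0^{-\sigma_j}|\,|1-p_0^{-\sigma_j'}|}{p_0}\ll\frac{(\ln p_0)^2}{p_0(\ln X)^2}(1+|\xi_j|)(1+|\xi_j'|). $$
Since $\sum_{p_0\le X^\rho}(\ln p_0)^2/p_0\ll(\rho\ln X)^2$, this proves (b).

Finally, cut $(-P/2,P/2)^d$ into $O(1)$ convex pieces, on each of which every $L_i$ is reduced to $(-P/2,P/2)$ by subtracting a constant multiple of $P$. Adding the estimates for the pieces gives the statements over $\Z_P^d$.
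\end{proof}

\subsection{Proof of Theorem \ref{uniform}}

The first estimate follows by expanding the norm and applying Lemma \ref{corr}(a) to subsets of the $4^s$ forms $x+\omega\cdot h$.

For the second, write $\ell=\ell_j=aWx+r$ and $\nu'=\nu_{F^j}$. We apply Lemma \ref{quoted}(b) with the majorant $(1+\nu_F)/(1+I(F))$. On $(-P/2,P/2)$ we may replace $\1_\PP(\ell)\nu_F$ by $\frac{\varphi(W)}W\Lambda(\ell)\nu'$, with a total error $o(P)$. This follows from \eqref{atprime}, since $\ln\ell(x)=\ln X+O(1)$ and higher prime powers contribute at most $X^{1/2+o(1)}$. Every subinterval is a difference of two intervals
$$ \cI_Y=\{x:0<\ell(x)\le Y\},\qquad Y\asymp X. $$
It is therefore enough to prove, for each $(s-1)$-step nilsequence $\beta$, that
\begin{equation}\label{goal}
\frac{\varphi(W)}W\sum_{x\in\cI_Y}\Lambda(\ell(x))\nu'(x)\beta(x)=I(F^j)\sum_{x\in\cI_Y}\beta(x)+o(P).
\end{equation}

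Put $n=\ell(x)$. Since real powers are defined in $G$, the sequence $\beta((n-r)/(aW))$ extends to a nilsequence in $n$ on the same nilmanifold. Expand $\nu'$. Each non-empty term confines $n$ to one class modulo $D=|a|Wq$, where $q\le X^{2\theta_s}$ is squarefree and coprime to $W$. This class is reduced because the tuple is prepared, and each $q$ arises at most $\tau(q)^{O(1)}$ times.

Apply Lemma \ref{BV} with $A$ large. The multiplicities are removed by the Cauchy--Schwarz inequality and the trivial bound $O(Y\ln Y/D)$ for each term. On the class in question,
$$ \frac{\varphi(W)}W\cdot\frac{DV}{\varphi(DV)}\1_{(n,V)=1}=\Lambda_z(n)\prod_{p\mid q,\ p>z}\frac p{p-1}=\Lambda_z(n)\Big(1+O\Big(\frac{\ln X}z\Big)\Big). $$
Hence the left side of \eqref{goal} equals
$$ \sum_{x\in\cI_Y}\Lambda_z(\ell(x))\nu'(x)\beta(x)+O\big(X(\ln X)^{C'-A/2}\big), $$
where $C'$ does not depend on $A$. The error is $o(P)$ for large $A$. By Lemma \ref{corr}(a), the non-negative function $\Lambda_z(\ell)\nu'$ has bounded mean on $\cI_Y$, and
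$$ \|\Lambda_z(\ell)\nu'-I(F^j)\|_{U^s(\cI_Y)}=o(1). $$
Lemma \ref{quoted}(c) now gives \eqref{goal}. \qed

\section{Main Lemmas}\label{ML}

\subsection{Dense models that cover every point}

Our first lemma turns a sieve minorant into a pointwise inequality. The proof adapts the duality approach to dense models \cite{Gow}, and uses products of dual functions as in \cite{GT08}.

\begin{lem}\label{cover}
Fix $s\ge2$, $r\ge1$ and $C\ge1$. Let $0\le f_1,\dots,f_r\le C\nu$ on $\Z_P$, where $\|\nu-1\|_{U^{2s}}=o(1)$. Suppose that a real function $\nu^-$ satisfies
$$ f_1+\dots+f_r\ge\nu^-,\qquad\E|\nu^-|\ll1,\qquad\|\nu^--1\|_{U^s}=o(1). $$
Then there are $g_1,\dots,g_r\colon\Z_P\to[0,C]$ with $\|f_i-g_i\|_{U^s}=o(1)$ and
$$ g_1(x)+\dots+g_r(x)\ge1\quad\text{for every }x\in\Z_P. $$
\end{lem}

\begin{proof}
Let $\tilde f_i$ be given by Lemma \ref{quoted}(a). Among all tuples of $[0,C]$-valued functions with sum at least $1$ everywhere, choose $(g_i)$ to minimize
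$$ \Delta=\sum_i\|\tilde f_i-g_i\|_{U^s}^{2^s}. $$
We must show that $\Delta=o(1)$. Put $e_i=\tilde f_i-g_i$ and
$$ D_i(x)=\E_{h\in\Z_P^s}\prod_{\omega\ne0}e_i(x+\omega\cdot h)=O(1). $$
Then $\Delta=\sum_i\E\,e_iD_i$. The competing tuples form a convex set. Differentiating along the segment from $(g_i)$ to any competitor $(g_i')$ gives $\sum_i\E(g_i'-g_i)D_i\le0$, and so
$$ \Delta\le\E\sum_i(\tilde f_i-g_i')D_i. $$

We choose $(g'_i)$ as follows. If some $D_i(x)\ge0$, put $g_i'(x)=C\1_{D_i(x)\ge0}$ for all $i$. Otherwise put $g_i'(x)=1$ for one index maximizing $D_i(x)$, and $g_i'(x)=0$ for the others. Let $M=\max(0,\min_i(-D_i))$. In both cases
$$ \sum_i(\tilde f_i-g_i')D_i\le M\Big(1-\sum_i\tilde f_i\Big). $$
Since $M\ge0$ and $\sum_if_i\ge\nu^-$, we obtain
$$ \Delta\le\E\,MR,\qquad R=1-\nu^-+\sum_i(f_i-\tilde f_i). $$
Note that $\E|R|\ll1$ and $\|R\|_{U^s}=o(1)$.

Any monomial in the $D_i$ can be written as
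$$ \prod_{l=1}^nD_{i_l}(x)=\E_{h^{(1)},\dots,h^{(n)}}\,\E_h\prod_{\omega\ne0}\ \prod_{l=1}^ne_{i_l}(x+\omega\cdot h+\omega\cdot h^{(l)}). $$
For given $h^{(1)},\dots,h^{(n)}$, the inner product is a bounded function of $x+\omega\cdot h$. The Gowers--Cauchy--Schwarz inequality therefore gives $\E\,R\prod_lD_{i_l}\ll_n\|R\|_{U^s}=o(1)$. By the Weierstrass theorem, for each fixed $\varepsilon>0$ the function $M$ is uniformly within $\varepsilon$ of a fixed polynomial in $D_1,\dots,D_r$. Hence $\Delta\le O(\varepsilon)+o(1)$.
\end{proof}

\subsection{Counting along lines}

The next lemma is the generalized von Neumann inequality of \cite[Section 7]{GT10}, with an extra factor that is constant along lines. We give the proof because the order of the weights must not depend on the coefficients of the forms.

\begin{lem}\label{count}
Let $L_1,\dots,L_T$ be fixed, pairwise non-parallel homogeneous forms on $\Z^d$, each involving $y_1$, and fix $s\ge T+1$. Let $f_i\colon\Z_P\to\R$ satisfy $|f_i|\ll1+\nu_{F_i}$ for weights $\nu_{F_i}$ of order $s$, and suppose that $\|f_i\|_{U^s}=o(1)$ for some $i$. Let $\Phi$ be a fixed smooth function on $(\R/\Z)^d$, and let $b\colon\Z_P^d\to[-1,1]$ be independent of $y_1$. Then
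$$ \E_{y\in\Z_P^d}\ \Phi(y/P)\,b(y)\prod_{i\le T}f_i(L_i(y))=o(1). $$
\end{lem}

\begin{proof}
We may assume that $s=T+1$, that $\|f_1\|_{U^s}=o(1)$, and that $|f_i|\le\nu_i$, where $\nu_i=(1+\nu_{F_i})/(1+I(F_i))$. By Lemma \ref{corr}(a), any product of at most $4^s$ of the $\nu_i$ along pairwise non-parallel forms has mean $1+o(1)$. By Fourier expansion, it suffices to treat $\Phi(y/P)=e(\xi\cdot y/P)$, uniformly in $\xi$.

Put $v_0=v_1=(1,0,\dots,0)$. For $2\le i\le T$, fix $v_i\in\Z^d$ at which $L_i$ vanishes and no other $L_l$ does. Replace $y$ by $y+h\cdot v=y+\sum_{i=0}^Th_iv_i$ and average over $h\in\Z_P^s$. The average takes the shape
$$ \E_{y,h}\,f(y,h)\prod_{i=0}^TG_i(y,h),\qquad f(y,h)=f_1(L_1(y+h\cdot v)), $$
where $G_i$ does not depend on $h_i$. Indeed, we take $G_i=f_i(L_i(y+h\cdot v))$ for $i\ge2$ and $G_1=e(\xi_1h_0/P)$, and we let $G_0$ consist of $b$ and the rest of the character. We have $|G_i|\le N_i$, where $N_0=N_1=1$ and $N_i=\nu_i(L_i(y+h\cdot v))$ for $i\ge2$.

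For $0\le n\le s$ and $\omega=(\omega_0,\dots,\omega_{n-1})\in\{0,1\}^n$, write
$$ h^\omega=(h_0^{\omega_0},\dots,h_{n-1}^{\omega_{n-1}},h_n,\dots,h_T), $$
where $h_i^0,h_i^1$ are independent copies of $h_i$. With $\mathsf C$ denoting complex conjugation, put
$$ Q_n=\E\prod_{\omega\in\{0,1\}^n}\mathsf C^{|\omega|}\Big(f\prod_{i\ge n}G_i\Big)(y,h^\omega)\cdot\prod_{i<n}\ \prod_{\omega:\,\omega_i=0}N_i(y,h^\omega). $$
Our average is $Q_0$. Since $G_n$ does not depend on $h_n$, the Cauchy--Schwarz inequality gives
$$ |Q_n|^2\le Q_{n+1}\cdot\E\prod_{\omega\in\{0,1\}^n}N_n(y,h^\omega)\ll Q_{n+1}. $$
So it remains to bound
$$ Q_s=\E\,\mathcal W\prod_{\omega\in\{0,1\}^s}f(y,h^\omega),\qquad\mathcal W=\prod_{i=2}^T\ \prod_{\omega:\,\omega_i=0}N_i(y,h^\omega). $$

Fix $v'\in\Z^d$ at which $L_1$ vanishes and no other $L_l$ does. Translating $y$ along $v'$ leaves $f$ unchanged, so we may replace $\mathcal W$ by its average $\mathcal W'$ over these translations. On expanding the square, we find
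$$ \E\,(\mathcal W'-1)^2\prod_\omega\nu_1(L_1(y+h^\omega\cdot v))=1-2+1+o(1). $$
Here at most $T2^s\le4^s$ forms occur in each term, and they are pairwise non-parallel. Indeed, forms arising from different $L_i$ have non-proportional $y$-parts, while those arising from the same $L_i$ are distinct and have the same $y$-part.

By one more application of the Cauchy--Schwarz inequality, we may replace $\mathcal W'$ by $1$ at a cost of $o(1)$. Since every $L_1(v_i)$ is nonzero, what remains is $\|f_1\|_{U^s}^{2^s}=o(1)$.
\end{proof}

\section{Maynard--Tao method}\label{MT}

We divide the tuple into blocks and use a second moment in each, following Banks, Freiberg and Maynard \cite{BFM} and Tao and Ziegler \cite{TZ}. The variational input is a simple form of Maynard's construction.

\begin{lem}\label{vari}
For every $\eta>0$ there are $k$ and a smooth $F$ on $[0,\infty)^k$, vanishing when $\sum_ju_j>\eta$, such that
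$$ I(F)=1,\qquad\sum_jI(F^j)\ge\tfrac12,\qquad\sum_{j\ne l}I(F^{jl})\le2. $$
\end{lem}

\begin{proof}
The ratio $\int ug(u)^2du\big/(\int g)^2$ equals $1/\ln U$ for $g(u)=u^{-1}\1_{[1,U]}(u)$. It is unchanged when $g$ is dilated or multiplied by a constant. After smoothing and rescaling, we obtain a non-negative $g\in C_c^\infty(0,\infty)$ with
$$ \int g=\int g^2=1,\qquad\int ug(u)^2du\le\eta/8. $$
Take $k$ so large that $g(ku)=0$ for $u>\eta/4$. Let $G$ be smooth with $\1_{u\le\eta/2}\le G(u)\le\1_{u\le\eta}$, and put
$$ f(u)=G\Big(\sum_ju_j\Big)\prod_{j=1}^k\sqrt k\,g(ku_j),\qquad F(u)=\int_{v_j\ge u_j\ (j\le k)}f(v)\,dv. $$
Then $I(F)$, $I(F^j)$ and $I(F^{jl})$ are the squared $L^2$ norms of $f$, $\int f\,du_j$ and $\iint f\,du_jdu_l$. By Markov's inequality, $k$ independent variables of density $kg(ku)^2$ have sum at most $\eta/4$ with probability at least $\frac12$. Hence
$$ \tfrac12\le I(F)\le1,\qquad I(F^j)\ge\frac1{2k},\qquad I(F^{jl})\le\frac1{k^2}. $$
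It remains to normalize $F$.
\end{proof}

\subsection{Tests}

Fix $t\ge1$, and put $s=t+1$ and $\theta=\theta_s$. For $i\ge1$, let $k_i$ and $F_i$ be given by Lemma \ref{vari} with $\eta=2^{-i-1}\theta$. Fix a smooth $\chi$ on $[0,\infty)$ with $\chi(0)=1$ and $\chi(u)=0$ for $u>\theta/4$. Put
$$ \kappa=I(\chi)\ge1,\qquad\lambda=\frac1{8\kappa^2},\qquad c=\frac\lambda8. $$
All these depend only on $t$.

\begin{dfn}\label{rich}
Let $K_1,\dots,K_r$ be disjoint subsets of a set $J$ with $|K_i|=k_i$, and let $\alpha_1,\dots,\alpha_r\ge0$ have sum $1$. The family
$$ \cA=\Big\{A\subseteq K_1\cup\dots\cup K_r:\ \sum_{i:\,A\cap K_i\ne\emptyset}\alpha_i\ge c\Big\} $$
is called a \emph{test} in $J$. A family of finite subsets of $J$ is \emph{rich} if it has a member in common with every test in $J$.
\end{dfn}

The \emph{prime pattern} of a prepared tuple $(\ell_j)_{j\in J}$ is $\Pi(x)=\{j\in J:\ell_j(x)\in\PP\}$.

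\begin{lem}\label{minorant}
Let $(\ell_j)_{j\in J}$ be a prepared tuple and let $\cA$ be a test in $J$. There are a weight $\nu$ of order $s$ and a function $\nu^-$ on $\Z_P$ such that
$$ \nu(x)\1_{\Pi(x)\in\cA}\ge\nu^-(x),\qquad\E|\nu^-|\ll1,\qquad\|\nu^--1\|_{U^s}=o(1). $$
\end{lem}

\begin{proof}
Put $K=\bigcup_iK_i$ and $F(u)=\prod_iF_i((u_j)_{j\in K_i})$. Then $I(F)=1$, and $F$ vanishes when $\sum_ju_j>\theta/2$. For distinct $j,l\in K$, let $\nu_{jl}$ be the weight attached to $F^{jl}\chi(u_j)\chi(u_l)$. For $l\in J\setminus K$, let $\nu_l$ be the weight attached to $F\chi(u_l)$. All these have order $s$, and \eqref{atprime} gives
$$ \1_\PP(\ell_j)\1_\PP(\ell_l)\,\nu_F\le\nu_{jl},\qquad\1_\PP(\ell_l)\,\nu_F\le B^{-1}\nu_l $$
in the two respective cases.

Every integer $S\ge0$ satisfies $\lambda S-\lambda^2S(S-1)\le\1_{S\ge1}$, since the left side is at most $(1+\lambda)^2/4$. Taking $S=|\Pi(x)\cap K_i|$, we get
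$$ \nu_i^-:=\lambda\sum_{j\in K_i}\1_\PP(\ell_j)\nu_F-\lambda^2\sum_{\substack{j,l\in K_i\\ j\ne l}}\nu_{jl}\ \le\ \nu_F\1_{\Pi\cap K_i\ne\emptyset}. $$
Define
$$ \nu^-=\sum_i\alpha_i\nu_i^--c\,\nu_F-B^{-1}\sum_{l\in J\setminus K}\nu_l. $$
Then $\nu^-\le\nu_F$ everywhere. If $\Pi(x)\not\subseteq K$, the last sum makes $\nu^-(x)\le0$. If $\Pi(x)\subseteq K$ but $\Pi(x)\notin\cA$, the term $c\,\nu_F$ does so. Hence $\nu^-\le\nu_F\1_{\Pi\in\cA}$.

By Theorem \ref{uniform} and $B\to\infty$, we have $\E|\nu^-|\ll1$ and $\|\nu^--\gamma\|_{U^s}=o(1)$ for a fixed constant
$$ \gamma\ge\frac\lambda2-2\lambda^2\kappa^2-c=c>0. $$
Dividing $\nu_F$ and $\nu^-$ by $\gamma$ completes the proof.
\end{proof}

\subsection{Prescribing a pattern for each form}

The following proposition is the main step. It gives each of up to $t$ forms a rich family of prime patterns, from which the patterns can be chosen \emph{independently}.

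\begin{prop}\label{select}
Let $L_1,\dots,L_T$ be fixed, pairwise non-parallel homogeneous forms on $\Z^d$, each involving $y_1$, and fix $0\le t'\le\min(t,T)$. For $i\le t'$, let $(\ell_{i,j})_{j\in J_i}$ be a prepared tuple with prime pattern $\Pi_i$. For $t'<i\le T$, let $\ell_i$ be a single prepared form. Put $n=\sum_{i\le t'}|J_i|+T-t'$.

Fix $\delta\in(0,1/4)$ such that $|L_i|<1/2$ on $[-2\delta,2\delta]^d$ for all $i$. Let $\cE$ be a set of $\gg P^{d-1}$ integer points in $[-\delta P,\delta P]^{d-1}$.

For large $X$ there are rich families $\cG_i$ on $J_i$ $(i\le t')$ with the following property. For every choice of sets $A_i\in\cG_i$, there are $\gg P^d(\ln X)^{-n}$ integer points $y\in[-P,P]\times\cE$ such that
$$ \Pi_i(L_i(y))=A_i\quad(i\le t'),\qquad\ell_i(L_i(y))\in\PP\quad(t'<i\le T). $$
\end{prop}

\begin{proof}
Each $J_i$ has only finitely many tests. For each test $\cA$ in $J_i$, take the weight $\nu_{i,\cA}$ of Lemma \ref{minorant}, and put
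$$ f_{i,\cA,A}=\nu_{i,\cA}\1_{\Pi_i=A}\qquad(A\in\cA). $$
By Theorem \ref{uniform}, a constant multiple of $1+\nu_{i,\cA}$ is a valid majorant in Lemma \ref{cover}. That lemma gives bounded non-negative functions $g_{i,\cA,A}$ with
$$ \|f_{i,\cA,A}-g_{i,\cA,A}\|_{U^s}=o(1),\qquad\sum_{A\in\cA}g_{i,\cA,A}\ge1. $$

For each integer point $y\in[-\delta P,\delta P]\times\cE$ and each pair $(i,\cA)$, choose $A\in\cA$ with $g_{i,\cA,A}(L_i(y))\ge1/|\cA|$. There are $O(1)$ possible lists of choices, so one list is shared by a set $\mathcal Y$ of $\gg P^d$ points. Let $\cG_i$ consist of the sets in this list that were chosen for the tests in $J_i$. By construction, $\cG_i$ is rich.

Now let $A_i\in\cG_i$ be given, say chosen for the test $\cA_i$. Write $f_i$, $g_i$, $\nu_i$ for the corresponding functions. Let $b$ be the indicator function of $(y_2,\dots,y_d)\in\cE$. Let $\Phi\colon(\R/\Z)^d\to[0,1]$ be smooth, equal to $1$ on $[-\delta,\delta]^d$ and supported on $[-2\delta,2\delta]^d$. Applying Lemma \ref{count} to one factor at a time, we get
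$$ \E_y\,\Phi(y/P)b(y)\prod_{i\le t'}f_i(L_i(y))=\E_y\,\Phi(y/P)b(y)\prod_{i\le t'}g_i(L_i(y))+o(1). $$
The points of $\mathcal Y$ show that the right side is $\gg1$.

To bring in the remaining forms we need majorants of order $T+1$. Fix a small $\rho\le\theta_{T+1}$. Let $f_i'$ be $f_i$ restricted to those $x$ at which no form used in $\nu_i$ has a prime factor at most $X^\rho$. If $\rho$ is small enough, Lemma \ref{corr}(b) shows that the last average is still $\gg1$ with $f_i'$ in place of $f_i$.

Let $K$ be the index set of $\nu_i$. On the support of $f_i'$, each form used in $\nu_i$ has $O(1/\rho)$ prime factors, and hence
$$ f_i'(x)\ll B^{|K|}=\nu_{F'}(x). $$
Here $F'$ is any smooth function with $F'(0)=1$ that vanishes when $\sum_ju_j>\rho$. So $f_i'$ is majorized by a weight of order $T+1$.

For $i>t'$, put $f_i'=B\1_\PP(\ell_i)$. By \eqref{atprime}, this equals $\1_\PP(\ell_i)\nu_{F'}$ for a function $F'$ as above in one variable. Theorem \ref{uniform} gives $\|f_i'-1\|_{U^{T+1}}=o(1)$. We may therefore insert these factors one at a time by Lemma \ref{count}, and obtain
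$$ \E_y\,\Phi(y/P)b(y)\prod_{i\le T}f_i'(L_i(y))\gg1. $$
The product is $\ll(\ln X)^n$. On the support of $\Phi$ we have $|L_i(y)|<P/2$, so no reduction modulo $P$ takes place. Every point that contributes is therefore of the required kind.
\end{proof}

\section{Ramsey method}\label{RM}

It remains to find one pattern that suits all the rich families. Part (b) below is the intersectivity argument of Bergelson \cite{Ber}, as used in \cite{TZ}.

\begin{lem}\label{ramsey}
\begin{enumerate}[(a)]
\item There is $R=R(t,m)\ge2$ such that, for any rich families $\cG_1,\dots,\cG_t$ on an ordered set of size $R$, some $m$-element set $A$ is an initial segment of a member of each $\cG_i$.
\item Let $\cG$ be a rich family on $\mathbb N$. Every infinite set $J\subseteq\mathbb N$ has an infinite subset, each finite subset of which lies in a member of $\cG$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Put $r=\lceil m/c\rceil$ and $k_0=k_1+\dots+k_r$. A test with $\alpha_i=1/r$ shows that every set of size $k_0$ contains a member of $\cG_i$ with at least $m$ elements. Suppose that no set $A$ as in the statement exists. Colour each $m$-element set by an index $i$ for which it is not an initial segment of a member of $\cG_i$. If $R$ is large, Ramsey's theorem gives a set of size $k_0$ whose $m$-element subsets all have the same colour $i$. This set contains a member of $\cG_i$ of size at least $m$, and its first $m$ elements give a contradiction.

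(b) Choose disjoint sets $K_1,K_2,\ldots\subseteq J$ with $|K_i|=k_i$. For each $r$, the family $\cG$ meets the test given by $K_1,\dots,K_r$ and any $(\alpha_i)$. By the minimax theorem, there is a probability measure on the members of $\cG$ contained in $K_1\cup\dots\cup K_r$ under which each event $A\cap K_i\ne\emptyset$ $(i\le r)$ has probability at least $c$.

Take a weak limit of these measures on $\{0,1\}^J$. The events are open and closed, so each has probability at least $c$ in the limit. By Fatou's lemma, infinitely many of them occur with probability at least $c$. Hence the closure of $\cG$ contains an infinite subset of $J$, and this subset has the required property.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{infinite}}

A \emph{direction} is a class of parallel forms. Call a sequence of systems a \emph{sunflower} if every form and every direction that occurs in two of the systems occurs in all of them.

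To each system attach the set consisting of its $t$ forms and its $t$ directions, and apply the Erd\H os--Rado lemma \cite{ER}. It follows that any sequence that is long enough in terms of $t$ and $R$ contains a sunflower of length $R$, and that any infinite sequence contains an infinite sunflower. Repetitions cause no trouble, since a constant sequence is a sunflower.

\begin{lem}\label{sun}
Let $\Psi_1,\dots,\Psi_k\colon\Z^d\to\Z^t$ be a sunflower of systems of finite complexity with admissible union. For large $X$ there are rich families $\cG_1,\dots,\cG_t$ on $\{1,\dots,k\}$ with the following property. If $A$ lies in a member of each $\cG_i$, then there are $\gg X^d(\ln X)^{-tk-1}$ points $n\in[-X,X]^d$ at which all forms of all $\Psi_j$ $(j\in A)$ take prime values $\asymp X$.
\end{lem}

\begin{proof}
After a unimodular change of variables, we may assume that every form involves the first coordinate. Let $L_1,\dots,L_T$ be primitive homogeneous forms representing the directions that occur. In each direction, either only one form occurs, or the $k$ systems have pairwise distinct forms. Number the directions so that those of the second kind are $L_1,\dots,L_{t'}$. Then $t'\le t$.

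Fix $n^*\in[-\frac12,\frac12]^d$ at which all linear parts are positive. By admissibility there is an integer point $n_0=Xn^*+O(W)$ at which all forms are coprime to $W$. Take $P$ with $\varepsilon X/2\le WP\le\varepsilon X$, where $\varepsilon>0$ is small and fixed. To a form $\psi=aL_i+b$ attach $\ell_\psi(x)=aWx+\psi(n_0)$, so that
$$ \psi(n_0+Wy)=\ell_\psi(L_i(y)). $$

If $\psi'=a'L_i+b'$ is a different form in the same direction, then $a\psi'(n_0)-a'\psi(n_0)=ab'-a'b$. This is nonzero, since two proportional forms in an admissible collection are equal. So the $\ell_\psi$ in each direction form a prepared tuple.

Apply Proposition \ref{select} with $J_i=\{1,\dots,k\}$, taking for $\cE$ all integer points of $[-\delta P,\delta P]^{d-1}$. For $t'<i\le t$, let $\cG_i$ be the family of all subsets. The lemma follows, since there are at most $tk$ forms and $P^d\gg X^d/\ln X$.
\end{proof}

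\begin{proof}[Proof of Theorem \ref{main}]
Take $k>R=R(t,m)$ so large that any $k$ systems contain a sunflower of length $R$. Apply Lemma \ref{sun} to this sunflower, and then Lemma \ref{ramsey}(a). This gives the bound, since $tR+1\le tk$. The same set $A$ occurs for arbitrarily large $X$, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{infinite}]
We may assume that the sequence is a sunflower. For each $k$, apply Lemma \ref{sun} to its first $k$ terms, and let $(\cG_i^{(k)})_{i\le t}$ be a tuple of families that occurs for arbitrarily large $X$.

Pass to a subsequence of $k$ along which, for each $i$ and each finite $A\subset\mathbb N$, the truth of $A\in\cG_i^{(k)}$ is eventually constant. The limiting families $\cG_i$ are rich on $\mathbb N$, because every test is a finite family. Applying Lemma \ref{ramsey}(b) $t$ times, we find an infinite set $J$ such that every finite $A\subset J$ lies in some $A_i\in\cG_i$ for each $i$. For a suitable $k$ we have $A_i\in\cG_i^{(k)}$ for all $i$. Hence $\bigcup_{j\in A}\Psi_j$ is prime-producing.
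\end{proof}

\subsection{Proof of Theorem \ref{lines}}

Put
$$ R=R(t,m),\qquad Q=\prod_{p\le tR}p,\qquad H=RQ,\qquad\cH=\{Q,2Q,\dots,RQ\}. $$
Suppose that, along a sequence of $X$, there are $\gg X^{d-1}$ points $a$ that satisfy the local condition but not the conclusion. Call them \emph{exceptional}. Put $L_i=\dot\psi_i$, let $c_i\ne0$ be the coefficient of $x$ in $\psi_i$, and fix $\delta$ as in Proposition \ref{select}. Take $P$ with $\varepsilon X/2\le WP\le\varepsilon X$ for a small fixed $\varepsilon>0$.

Cut $\cB$ into $O(1)$ boxes of side at most $\delta WP$, and cut each box into residue classes modulo $W$. One piece contains $\gg P^{d-1}$ exceptional points. Let $a_0$ be one of them, and write the exceptional points of this piece as $a_0+W\cE$. Then $\cE$ is as required in Proposition \ref{select}.

There is an integer $x_0$ within $W$ of the midpoint of $\cI$ such that
$$ (\psi_i(x_0+h,a_0),W)=1\qquad(i\le t,\ h\in\cH). $$
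Indeed, for $p\le tR$ every $h\in\cH$ vanishes modulo $p$, and we use the local condition on $a_0$. For $p>tR$, each $\psi_i(\cdot,a_0)$ has at most one root modulo $p$, so at most $tR<p$ classes are excluded.

Let $J_i$ be the set of integers $j$ with $|j|\le|c_i|H$ and $(\psi_i(x_0,a_0)+j,W)=1$. It contains $c_i\cH$. On passing to a subsequence of $X$, we may assume that $J_i$ is fixed. Then the forms
$$ \ell_{i,j}(u)=Wu+\psi_i(x_0,a_0)+j\qquad(j\in J_i) $$
make up a prepared tuple. Proposition \ref{select}, with $t'=T=t$, gives rich families $\cG_i$ on $J_i$.

A test in $c_i\cH$ is also a test in $J_i$, so the family $\{A\subseteq\cH:c_iA\in\cG_i\}$ is rich on $\cH$. By Lemma \ref{ramsey}(a), there are sets $A_i\subseteq\cH$ with $c_iA_i\in\cG_i$ that have the same first $m$ elements $h_1<\dots<h_m$. Take a point $y$ from Proposition \ref{select} for the patterns $c_iA_i$, and put $(x,a)=(x_0,a_0)+Wy$.

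The integers within $|c_i|H$ of $\psi_i(x,a)$ that are not indexed by $J_i$ share a factor with $W$, and so are composite. The primes in this range are therefore exactly the numbers $\psi_i(x+h,a)$ with $h\in A_i$. Hence $\psi_i(x+h_1,a),\dots,\psi_i(x+h_m,a)$ are consecutive primes for every $i$. The integers $x+h_l$ lie in $\cI$ because $\varepsilon$ is small. This contradicts the fact that $a$ is exceptional. \qed

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{examples}]
For (i), apply Theorem \ref{lines} to $(x,x+a_2,\dots,x+a_t)$ on $[X,2X]\times[0,X]^{t-1}$.

For (ii), take $X=N$ and apply it to $(x,x+a,N-2x-a)$ on $[N/8,N/4]^2$. The local condition holds whenever $6\mid a$, so some such $a$ satisfies the conclusion.

For (iii), apply it to $(x,a-x)$ on $[X/5,2X/5]\times[X/2,X]$, and sum over dyadic ranges. The local condition says that $a=N$ is even. Taking $m=2$ gives $\Xi^*\le H(2,2)$. Since $\mathfrak S(N)\ll\ln\ln N$, this implies $\Xi=0$.
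\end{proof}

\begin{proof}[Proof of Corollary \ref{translates}]
A union of translates of $\Psi$ has no obstruction at $p$ if the translation vectors all vanish modulo $p$, or if they occupy fewer than $p/t$ classes modulo $p$. The second case holds because each form vanishes on a proportion at most $1/p$ of the points.

For (i), put $k=k(t,m)$ and $Q=\prod_{p\le tk}p$. Any $k$ translates by vectors of $Q\Z^d$ have admissible union. Choose $k$ vectors independently and uniformly from $Q\Z^d\cap[-V,V]^d$. By Theorem \ref{main}, some $m$ of them give a prime-producing union. Hence at least a proportion $\binom km^{-1}$ of the $m$-tuples from this set do so, for every $V$.

For (ii), fix $v\in\Z^d$ with all $\dot\psi_i(v)>0$. The vectors $(2tj)!\,v$ $(j\ge1)$ all vanish modulo $p$ if $p\le2t$. Otherwise they occupy fewer than $p/(2t)+1<p/t$ classes. Theorem \ref{infinite} gives a subsequence $(a_i)$ for which $\bigcup_{i<j}\Psi(\cdot+a_i)$ is prime-producing for every $j$. Choose $b_j$ to be a point at which the forms of this union take sufficiently large prime values.
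\end{proof}

For $t=1$, Maynard and Tao need only $k=e^{O(m)}$ forms. The growth of our bound comes mainly from Lemma \ref{ramsey}(a).

\begin{que}
Can one take $k(t,m)=\exp(O_t(m))$ in Theorem \ref{main}?
\end{que}

\end{document}
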